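# Direct summands of the topological knot concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We turn Casson–Gordon signatures and Heegaard Floer correction terms into concordance homomorphisms with values in $\mathbb Z$ and $\mathbb Z/2$. We show that the topological concordance group has a direct summand $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$ consisting of algebraically slice, rationally slice knots. This answers a question of Hom, Kang and Park. We also show that every term of the Cochran–Orr–Teichner filtration has a $\mathbb Z^\infty$ summand. Finally, we prove the conjecture of Hedden, Kim and Livingston that the smooth concordance group of topologically slice knots has a $(\mathbb Z/2)^\infty$ summand.

## 1. Introduction

Let $\mathcal C$ and $\mathcal C^{top}$ be the smooth and topological knot concordance groups. A superscript $\infty$ denotes a countably infinite direct sum.

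### Previous results

*Rationally slice knots.* A knot is rationally slice if it bounds a disc in a rational homology ball. Cha [Cha07] found a subgroup $(\mathbb Z/2)^\infty$ of such knots. Hom, Kang, Park and Stoffregen [HKPS] found a subgroup $\mathbb Z^\infty\subset\mathcal C$, and Hom, Kang and Park [HKP] found one consisting of topologically slice knots. Both proofs use involutive Floer homology. Question 1.4 of [HKP] asks whether any rationally slice knot has infinite order in $\mathcal C^{top}$.

*Algebraically slice knots.* The kernel of Levine's map [Lev] from $\mathcal C^{top}$ to the algebraic concordance group contains $\mathbb Z^\infty$ and $(\mathbb Z/2)^\infty$ [CG, Jia, Liv99]. Every term $\mathcal F_n$ of the solvable filtration [COT03] has infinite rank [COT04, CT, CHL]. These results give subgroups, not summands. Livingston [Liv03] split a copy of $\mathbb Z$ off the *smooth* group of algebraically slice knots. To our knowledge, no homomorphism $\mathcal C^{top}\to\mathbb Z$ was known to be nonzero on an algebraically slice knot.

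*Topologically slice knots.* The subgroup $\mathcal T\subset\mathcal C$ of topologically slice knots has a $\mathbb Z^\infty$ summand [Hom]. Hedden, Kim and Livingston [HKimL] proved that it contains $(\mathbb Z/2)^\infty$, and conjectured that it has such a summand.

### New results

**Theorem A.** *There are knots $K_m,L_m$ ($m\ge m_0$) with the following properties.*

1. *They are algebraically slice, and they bound smooth discs in rational homology balls. Each $L_m\#L_m$ is smoothly slice.*
2. *There is a homomorphism $\mathcal C^{top}\to\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$ sending the $K_m$ to the standard generators of the first factor and the $L_m$ to those of the second.*

*Hence these knots generate a direct summand $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$ of $\mathcal C^{top}$ and of $\mathcal C$.*

In particular, the groups of rationally slice knots and of algebraically slice knots have such summands in both categories.

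**Theorem B.** *For every $n$, the subgroup $\mathcal F_n\subset\mathcal C^{top}$ has a direct summand isomorphic to $\mathbb Z^\infty$.*

**Theorem C.** *The group $\mathcal C$ has a direct summand $(\mathbb Z/2)^\infty$ contained in $\mathcal T$.*

### Method

Casson–Gordon invariants and correction terms are functions on a finite group. For a slice knot they vanish on some unspecified metabolizer. The idea of collecting such data in a Witt-type group is due to Gilmer [Gil]. In Section 2 we compute the Witt group of such functions by Fourier analysis. Each class decomposes into indecomposable pieces, which can cancel only in pairs. Counting the pieces gives homomorphisms.

The examples for Theorem A combine symmetric infection of the figure-eight knot, as in [Liv99, Cha07, HKimL], with the behaviour of Casson–Gordon signatures under satellites of nonzero winding number, as in [Lit, HKirkL, Mil]. For Theorem B we iterate the Witt construction along towers of covers. Towers of $p$-covers were used for links by Cha [Cha10], and our test knots follow Cochran and Teichner [CT].

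## 2. The Witt group of weighted forms

Fix a torsion-free abelian group $V$ and a sign. A *weighted form* is a quadruple $X=(H,b,t,f)$, where:

- $H$ is a finite abelian group;
- $b\colon H\times H\to\mathbb Q/\mathbb Z$ is a nonsingular bilinear form, symmetric or skew-symmetric according to the sign;
- $t$ is an isometry of $b$;
- $f\colon H\to V$ is a $t$-invariant function with $f(0)=0$.

In this section all subgroups are $t$-invariant. The sum $X\oplus X'$ is the orthogonal sum, with function $f(x)+f'(x')$. We put $-X=(H,-b,t,-f)$.

A *metabolizer* of $X$ is a subgroup $L$ with $L=L^\perp$ and $f|_L=0$. If one exists, $X$ is *metabolic*. Write $X\sim X'$ if $X\oplus -X'$ is metabolic.

**Lemma 2.1.** *This is an equivalence relation, and the classes form an abelian group $\mathcal W$ under $\oplus$. A weighted form is zero in $\mathcal W$ exactly when it is metabolic.*

*Proof.* The diagonal is a metabolizer of $X\oplus-X$, and only transitivity needs an argument. Let $L$ and $L'$ be metabolizers of $X\oplus-X'$ and $X'\oplus-X''$. In $X\oplus-X'\oplus X'\oplus-X''$, let $\Delta$ be the diagonal of the middle two factors, and put $\Lambda=((L\oplus L')\cap\Delta^\perp)+\Delta$. The modular law gives
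$$\Lambda^\perp=((L\oplus L')+\Delta)\cap\Delta^\perp=\Lambda .$$
So $\Lambda/\Delta$ is its own annihilator in $\Delta^\perp/\Delta=H\oplus H''$. It consists of the pairs $(x,x'')$ with $(x,x')\in L$ and $(x',x'')\in L'$ for some $x'$. For such a pair, $f(x)=f'(x')=f''(x'')$. ∎

Let $\mathcal W_0\subset \mathcal W$ be the subgroup represented by forms with $f=0$. Replacing $f$ by $0$ defines a retraction $\mathcal W\to\mathcal W_0$.

Call a subgroup $I\subset H$ *null* if $I\subset I^\perp$ and
$$f(x+y)=f(x)\qquad\text{for all }x\in I^\perp,\ y\in I .$$
An *atom* is a weighted form that has $f\neq0$, has no nonzero null subgroup, and is not the sum of two weighted forms on nonzero groups. We consider atoms up to isomorphism.

**Theorem 2.2.** *There is a direct sum decomposition*
$$\mathcal W=\mathcal W_0\ \oplus\bigoplus_{\{A,-A\},\ A\not\cong-A}\mathbb Z\cdot[A]\ \oplus\ \bigoplus_{A\cong-A}(\mathbb Z/2)\cdot[A],$$
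*where $A$ runs over atoms. The group of any atom occurring in $[X]$ is a subquotient of the group of $X$.*

*Proof.* **Generation.** If $I$ is null, then $b,t,f$ descend to a weighted form on $I^\perp/I$. This form is equivalent to $X$, by the metabolizer $\{(x,x+I):x\in I^\perp\}$. Repeating this, we reach a form with no nonzero null subgroup. Split it into indecomposable summands. A null subgroup of a summand is null in the sum, so each summand is an atom or has $f=0$.

**Relations.** It remains to prove the following statement.

> If $X_0$ has $f=0$, the $A_i=(H_i,b,t,f_i)$ are atoms, and $X_0\oplus A_1\oplus\dots\oplus A_r$ has a metabolizer $L$, then the indices can be partitioned into pairs $\{i,j\}$ with $A_j\cong-A_i$.

Embed $V$ in $V\otimes_{\mathbb Z}\mathbb C$ and write $e(s)=e^{2\pi is}$. Since $f_i(0)=0$, its Fourier expansion has the form
$$f_i(x)=\sum_{v\in S_i}c(v)\bigl(e(b(v,x))-1\bigr),\tag{1}$$
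where $S_i\subset H_i\setminus\{0\}$ is nonempty and $t$-invariant, and every $c(v)$ is nonzero.

*Step 1. If $H_i$ is the sum of mutually orthogonal subgroups whose union contains $S_i$, then only one of them is nonzero.*

Nonsingularity of $b$ makes the sum direct and each subgroup nonsingular. Each term of (1) depends on only one component of $x$. So the subgroups decompose $A_i$, which is indecomposable.

*Step 2. $S_i$ generates $H_i$.*

Let $B$ be the subgroup it generates. By (1), $f_i$ is invariant under translation by $B^\perp$. Thus $B\cap B^\perp$ is null, hence zero, and $H_i=B\oplus B^\perp$. Step 1 gives $B^\perp=0$.

*Step 3. $L\cap H_i=0$.*

Put $I=L\cap H_i$. An element of $H_i$ annihilates the projection of $L$ to $H_i$ exactly when it lies in $L^\perp=L$. Hence this projection is the annihilator of $I$ in $H_i$. For $y\in I$ and $\ell\in L$ with component $\ell_i\in H_i$, we have
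$$0=f(\ell+y)-f(\ell)=f_i(\ell_i+y)-f_i(\ell_i).$$
So $I$ is null in $A_i$, hence zero.

*Step 4. The pairing.*

The sum over $i$ of the expressions (1) vanishes on $L$. Two elements $v,u$ define the same character of $L$ exactly when $v-u\in L$. By Step 3, the elements of a single $S_i$ define distinct nontrivial characters of $L$. Characters are linearly independent, so for each $v\in S_i$ there are $j\ne i$ and $u\in S_j$ with $v-u\in L$. In other words,
$$S_i\subset\bigcup_{j\neq i}D_{ij},\qquad D_{ij}=H_i\cap(L+H_j).$$

Let $i,j,k$ be distinct. Suppose $v,v'\in H_i$, $u\in H_j$ and $u'\in H_k$ satisfy $v-u,\ v'-u'\in L$. Then
$$0=b(v-u,v'-u')=b(v,v').$$
Thus $D_{ij}\perp D_{ik}$. By Steps 1 and 2, there is exactly one $j=j(i)$ with $D_{ij}\ne0$, and $D_{ij}=H_i$. Step 3 then gives $D_{ji}\neq0$, so $j(j(i))=i$.

Therefore $L\cap(H_i\oplus H_j)$ is the graph of a $t$-equivariant isomorphism $H_i\to H_j$. Both $b$ and $f$ vanish on this graph, so $A_j\cong-A_i$. ∎

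For each atom $A$ we obtain a *multiplicity homomorphism* $\mu_A$ on $\mathcal W$, with $\mu_A(A)=1$ and $\mu_A(\mathcal W_0)=0$. It takes values in $\mathbb Z$ if $A\not\cong-A$, and in $\mathbb Z/2$ otherwise.

**Corollary 2.3.** *Suppose that $(H,b,t,0)$ is metabolic. If all multiplicities of $X=(H,b,t,f)$ vanish, then $X$ is metabolic. If all its integer multiplicities vanish, then $X\oplus X$ is metabolic.*

*Proof.* In each case the class in question lies in $\mathcal W_0$, and the retraction sends it to zero. ∎

## 3. Proof of Theorem C

Let $Y$ be the double branched cover of a knot $K$. Let $H=H^2(Y;\mathbb Z)$, with its linking form $b$. For $x\in H$, let $\mathfrak s_x$ be the spin$^c$ structure with first Chern class $x$. Using the correction terms of [OS], define
$$D(K)=(H,b,\mathrm{id},f),\qquad f(x)=d(Y,\mathfrak s_x)-d(Y,\mathfrak s_0)\in\mathbb Q .$$
Correction terms are additive. If $K$ is smoothly slice, they vanish on a metabolizer of $b$. So $D$ is a homomorphism $\mathcal C\to\mathcal W$.

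We use the following result of [HKimL, Theorem 3.2 and its proof in §3.1]. For an infinite set of integers $n$, with the numbers $4n^2+1$ pairwise coprime, there are knots $G_n$ (there denoted $K_{D_{k_n},n}\#K_{U,n}$) such that:

- $G_n$ is topologically slice, and $2G_n=0$ in $\mathcal C$;
- the group $H$ of $G_n$ is $(\mathbb Z/(4n^2+1))^2$;
- the function $x\mapsto d(Y,\mathfrak s_x)$ does not vanish identically on any metabolizer of $b$.

Since $2G_n=0$, we have $d(Y,\mathfrak s_0)=0$. Hence $D(G_n)$ is not metabolic. Its linking form is metabolic because $G_n$ is topologically slice, and its integer multiplicities vanish because $G_n$ is torsion. By Corollary 2.3 there is an atom $A_n\cong-A_n$ with $\mu_{A_n}D(G_n)=1$.

The group of $A_n$ is nonzero, and its order divides $(4n^2+1)^2$. Coprimality shows that the $A_n$ are distinct and that $\mu_{A_n}D(G_l)=0$ for $l\neq n$. Any knot involves only finitely many atoms. So $(\mu_{A_n}D)_n$ is a homomorphism $\mathcal C\to(\mathbb Z/2)^\infty$, and the knots $G_n$ split it. ∎

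## 4. Homomorphisms from Casson–Gordon signatures

### Signature defects

Let $Y$ be a closed oriented 3-manifold and $\alpha\colon H_1(Y)\to S^1$ a character. Let $\rho(Y,\alpha)$ be the invariant of [APS], normalized so that
$$\rho(\partial W,\alpha)=\operatorname{sign}_\alpha W-\operatorname{sign}W$$
whenever $\alpha$ extends over $W$. As is standard, $W$ may be a topological manifold.

We use characters $\chi z^\epsilon$, where $\chi$ has finite order $d$, $\epsilon\in H^1(Y;\mathbb Z)$ and $z\in S^1$. The bordism group $\Omega_3(\mathbb Z/d\times\mathbb Z)$ is finite. It follows that $z\mapsto\rho(Y,\chi z^\epsilon)$ is a rational-valued step function with finitely many discontinuities.

Write $M(J)$ for zero surgery on a knot $J$. We choose orientations so that $\rho(M(J),z^\epsilon)$ is the Levine–Tristram signature $\sigma_J(z)$ whenever $\Delta_J(z)\neq0$.

**Lemma 4.1.** *Let $\gamma\subset Y$ and $\gamma'\subset Y'$ be oriented knots, and let $\alpha,\alpha'$ be characters with $\alpha(\gamma)=\alpha'(\gamma')$. Glue $Y\times[0,1]$ to $Y'\times[0,1]$ along tubular neighbourhoods of $\gamma\times1$ and $\gamma'\times1$. This gives a cobordism $Z$ from $Y\sqcup Y'$ to a manifold $Y''$, with an induced character $\alpha''$.*

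*Assume that $\gamma'$ has infinite order in $H_1(Y')$, and that either $\alpha'(\gamma')\ne1$ or $\alpha'$ is trivial. Then*
$$\rho(Y'',\alpha'')=\rho(Y,\alpha)+\rho(Y',\alpha').$$

*Proof.* With twisted or untwisted complex coefficients, the first homology of the gluing solid torus injects into that of $Y'$. By Mayer–Vietoris, $H_2(Z)$ comes from the boundary. So both signatures of $Z$ vanish. ∎

### Casson–Gordon signatures

Let $n$ be a prime power, or $1$. Let $E_n(K)$, $M_n(K)$ and $\Sigma_n(K)$ be the $n$-fold cyclic cover of the exterior of $K$, the $n$-fold cyclic cover of $M(K)$, and the branched cover. Then
$$H_1(M_n(K))=H_1(E_n(K))=H_1(\Sigma_n(K))\oplus\mathbb Z,$$
where the lifted meridian generates $\mathbb Z$. Let $\epsilon$ be the projection to $\mathbb Z$. For a character $\chi$ of $H_1(\Sigma_n(K))$, put
$$s^n_K(\chi,z)=\rho(M_n(K),\chi z^\epsilon).$$
We regard step functions as equal if they agree outside a finite set. Thus $s^1_K=\sigma_K$.

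Let $b$ be the linking form of $\Sigma_n(K)$, let $t$ be the deck transformation, and put $\chi_x=e(b(x,\cdot))$. We use the theorem of Casson and Gordon in the following form. It holds for locally flat discs by [FQ].

**Theorem 4.2** ([CG]; see also [Lit]). *If $K$ is topologically slice, there is a $t$-invariant subgroup $L=L^\perp$ of $H_1(\Sigma_n(K))$ such that $s^n_K(\chi_x,\cdot)=0$ for $x=0$ and for every $x\in L$ of prime power order.*

*Infection* of a knot $P$ by a knot $J$, along an unknotted curve $\eta\subset S^3\setminus P$, replaces a tubular neighbourhood of $\eta$ by the exterior of $J$. The result is the satellite with pattern $P\subset S^3\setminus\eta$ and companion $J$. We need the following case of Litherland's formula [Lit], and include a proof to fix conventions.

**Lemma 4.3.** *Let $K$ be obtained in this way. Suppose that $w=\operatorname{lk}(\eta,P)$ is positive and divides $n$. Put $k=n/w$, and let $\eta_1,\dots,\eta_w$ be the components of the preimage of $\eta$ in $\Sigma_n(P)$. There is an orthogonal decomposition*
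$$H_1(\Sigma_n(K))=H_1(\Sigma_n(P))\oplus H_1(\Sigma_k(J))^{w}.$$
*Curves lying over the exterior of $\eta$ keep their classes in the first summand. The map $t$ permutes the last $w$ summands cyclically, and $t^w$ acts on each as the deck transformation of $\Sigma_k(J)$. For $\chi=(\chi_0,\dots,\chi_w)$,*
$$s^n_K(\chi,z)=s^n_P(\chi_0,z)+\sum_{i=1}^w s^k_J\bigl(\chi_i,\ \chi_0(\eta_i)\,z\bigr).$$

*Proof.* The covers for $K$ are obtained from those for $P$ by replacing a neighbourhood of each $\eta_i$ by a copy of $E_k(J)$. The meridian of $\eta_i$ becomes a lifted longitude of $J$, which bounds a lifted Seifert surface. A parallel of $\eta_i$ becomes the lifted meridian of $J$. Mayer–Vietoris gives the decomposition and the action of $t$.

A torsion class in a copy of $E_k(J)$ has a multiple that bounds inside that copy. A 2-chain in $\Sigma_n(P)$ transverse to the $\eta_i$ gives one in $\Sigma_n(K)$ on replacing meridian discs by Seifert surfaces. These two facts identify the linking form.

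Finally, $\chi z^\epsilon$ takes the value $\chi_0(\eta_i)z$ on a parallel of $\eta_i$. This differs from $1$ for all but finitely many $z$. Apply Lemma 4.1 once for each $i$, with $Y'=M_k(J)$ and $\gamma'$ the core of its surgery solid torus. ∎

Now fix a prime $q$ and a point $u\in S^1$. For a step function $g$, let $j_u g$ be its counterclockwise jump at $u$. Let $H$ be the $q$-primary part of $H_1(\Sigma_n(K))$, and define
$$\Phi_{n,q,u}(K)=(H,b,t,f),\qquad f(x)=j_u\,s^n_K(\chi_x,\cdot)-j_u\,s^n_K(1,\cdot)\in\mathbb Q .$$
The function $f$ is $t$-invariant because $t$ preserves $\epsilon$ and the orientation of $M_n(K)$.

**Proposition 4.4.** *The map $\Phi_{n,q,u}$ is a homomorphism $\mathcal C^{top}\to\mathcal W$. For fixed $K,n,q$, we have $\Phi_{n,q,u}(K)\in\mathcal W_0$ for all but finitely many $u$.*

*Proof.* Connected sum is infection along a meridian, and the lifted meridian is null-homologous in the branched cover. So Lemma 4.3 gives additivity. If $K$ is slice, the $q$-primary part of the subgroup in Theorem 4.2 is a metabolizer. The last assertion holds because the functions $s^n_K(\chi,\cdot)$ have finitely many jumps in total. ∎

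## 5. Proof of Theorem A

From now on $\mathbb F=\mathbb Z/5$ and $\zeta=e^{2\pi i/5}$. Let $\kappa$ be the Legendre symbol on $\mathbb F$:
$$\kappa(0)=0,\qquad\kappa(\pm1)=1,\qquad\kappa(\pm2)=-1 .$$

### The knots

The figure-eight knot $4_1$ is strongly negative amphichiral. It can be placed so that it is invariant under $\tau(x)=-x$ on $\mathbb R^3\cup\infty$ and contains both fixed points.

**Lemma 5.1.** *There is a curve $\eta\subset S^3\setminus 4_1$ such that $\eta\cup\tau\eta$ is a two-component unlink and each component has linking number $2$ with $4_1$. It can be chosen so that, for a generator $g$ of $H_1(\Sigma_2(4_1))\cong\mathbb F$, the lifts of $\eta$ represent $\pm g$ and the lifts of $\tau\eta$ represent $\pm2g$.*

*Proof.* Start with the projection $\eta$ of a loop representing $(g,1)\in H_1(E_2(4_1))$. The quotient by $\tau$ of the complement of the fixed points is $\mathbb{RP}^2\times\mathbb R$. After a perturbation, $\eta$ projects to a null-homotopic knot in this quotient.

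Ambient isotopies and crossing changes turn this knot into the boundary of an embedded disc. Carry the image of $4_1$ along during the isotopies, and make each crossing change in a small ball that misses it. The homotopy class of $\eta$ in the knot complement is unchanged. The disc lifts to disjoint discs bounded by $\eta$ and $\tau\eta$.

The map $\tau$ reverses the orientations of both $S^3$ and $4_1$, so it preserves linking numbers with $4_1$. A lift of $\tau$ to $\Sigma_2(4_1)$ negates the linking form. It therefore acts on $\mathbb F$ by a square root of $-1$, that is, by $\pm2$. The deck transformation acts by $-1$. ∎

Let $J_m$ be a twist knot with Alexander polynomial $mt-(2m-1)+mt^{-1}$. Its signature function jumps exactly at $\omega_m^{\pm1}$, where
$$\omega_m=e^{i\vartheta_m},\qquad \cos\vartheta_m=1-\tfrac1{2m}.$$
Write $h=\pm2$ for the jump at $\omega_m$.

Let $R_m$ be obtained from $4_1$ by infecting along $\eta$ by $J_m$ and along $\tau\eta$ by $-J_m$. Twist knots are reversible, so the second gluing can be taken to be the image of the first under $\tau$. Then $\tau$ extends, and $R_m$ is strongly negative amphichiral.

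Let $T$ be the $(2,5)$ torus knot and let $C_m$ be the $(2,5)$-cable of $R_m$. Define
$$K_m=C_m\#-T,\qquad L_m=R_m\#4_1 .$$

### Proof of part (1)

By Kawauchi [Kaw], strongly negative amphichiral knots are smoothly slice in rational homology balls. They also have order at most two in $\mathcal C$. So $L_m$ is rationally slice and $2L_m=0$.

There is a concordance from $R_m$ to the unknot in a rational homology $S^3\times[0,1]$. It matches the zero framings, because the second rational homology vanishes. Cabling it gives a rational concordance from $C_m$ to $T$. So $K_m$ is smoothly rationally slice.

In the algebraic concordance group, infection by $J$ with winding number two adds $i_2[J]$, where $i_2$ is the homomorphism induced by $t\mapsto t^2$ [Lit, LM]. Hence $[R_m]=[4_1]$, so $[L_m]=0$ and $[K_m]=i_2[4_1]$. The last class has Alexander polynomial $(t^2-t-1)(t^2+t-1)$. The two factors are coprime and are exchanged by $t\mapsto t^{-1}$, so the class is zero.

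### The signature jumps

The angles $\vartheta_m$ decrease strictly to $0$. So we can choose $m_0$ such that the points
$$\zeta^x\omega_m^{\pm1}\qquad(x\in\mathbb F,\ m\ge m_0)$$
are distinct, and none is a discontinuity of any of the finitely many functions $s^2_{4_1}(\chi,\cdot)$, $s^2_T(\chi,\cdot)$, $s^4_T(\chi,\cdot)$. Let $l,m\geq m_0$, and put $u_m=\zeta\omega_m$.

Label the characters of $H_1(\Sigma_2(R_l))\cong\mathbb F$ by $a\in\mathbb F$, where $\chi(g)=\zeta^a$. Two applications of Lemma 4.3 give
$$\begin{aligned}s^2_{R_l}(a,z)-s^2_{4_1}(a,z)&=\sigma_{J_l}(\zeta^az)+\sigma_{J_l}(\zeta^{-a}z)-\sigma_{J_l}(\zeta^{2a}z)-\sigma_{J_l}(\zeta^{-2a}z)\\&=\kappa(a)\sum_{x\in\mathbb F}\kappa(x)\,\sigma_{J_l}(\zeta^xz).\end{aligned}$$
For $c\in\mathbb F$, the function $\sigma_{J_l}(\zeta^{x+c}z)$ jumps at $z=u_m$ only if $l=m$ and $x=-1-c$. Therefore
$$j_{u_m}\bigl[z\mapsto s^2_{R_l}(a,\zeta^cz)\bigr]=\delta_{lm}\,h\,\kappa(a)\,\kappa(1+c).\tag{2}$$

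The knot $C_l$ is obtained by infecting $T$ by $R_l$ along the axis $\beta$ of the closed 2-braid. We have $H_1(\Sigma_4(T))\cong\mathbb F$ with $t=-1$, because $|\Delta_T(-1)|=5$ and $|\Delta_T(\pm i)|=1$.

The two lifts of $\beta$ to the lens space $\Sigma_2(T)$ are the cores of a genus one Heegaard splitting, so each generates its first homology. Each of the two lifts $\beta_1,\beta_2$ to $\Sigma_4(T)$ double covers one of these cores. Hence $[\beta_1]=-[\beta_2]$ generates $H_1(\Sigma_4(T))$. Label the characters of this group by $c\in\mathbb F$, where $\chi(\beta_1)=\zeta^c$.

Identify $H=H_1(\Sigma_4(C_l))$ with its character group by $x\mapsto\chi_x$. Lemma 4.3 gives an orthogonal decomposition $H=\mathbb F^3$ with coordinates $(a_1,a_2,c)$, where $a_1$ and $a_2$ belong to the two copies of $H_1(\Sigma_2(R_l))$. After changing the sign of $a_2$ if necessary,
$$t(a_1,a_2,c)=(-a_2,a_1,-c).$$
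The same lemma gives
$$s^4_{C_l}\bigl((a_1,a_2,c),z\bigr)=s^4_T(c,z)+s^2_{R_l}(a_1,\zeta^cz)+s^2_{R_l}(a_2,\zeta^{-c}z).$$
By (2), $\Phi_{4,5,u_m}(C_l)$ has zero function if $l\ne m$. For $l=m$, its function is
$$f(a_1,a_2,c)=h\bigl(\kappa(a_1)\kappa(1+c)+\kappa(a_2)\kappa(1-c)\bigr).\tag{3}$$

**Lemma 5.2.** *The form $A_m=\Phi_{4,5,u_m}(C_m)$ is an atom, and $A_m\not\cong-A_m$.*

*Proof.* The map $t$ has three distinct eigenvalues, with eigenlines
$$\ell_\pm=\{(a,\pm2a,0)\},\qquad \ell_0=\{(0,0,c)\}.$$
Invariant subgroups are sums of these lines. The form $b$ vanishes on each of $\ell_\pm$, and it is nonsingular on $U=\ell_+\oplus\ell_-$ and on $\ell_0$. So $\ell_\pm$ are the only candidates for a nonzero null subgroup, and $U\oplus\ell_0$ is the only candidate for a decomposition.

By (3),
$$f(1,\pm2,0)=0,\qquad f(0,0,1)=0,\qquad f(1,\pm2,1)=-h .$$
Since $\ell_\pm^\perp=\ell_\pm\oplus\ell_0$, these values show that neither $\ell_+$ nor $\ell_-$ is null. They also show that $f$ is not additive on $U\oplus\ell_0$. So $A_m$ is an atom.

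An isomorphism $A_m\to-A_m$ would preserve $U$, $\ell_0$ and $|f|$. It would negate the form on $\ell_0$, so it would multiply $c$ by $\pm2$. But by (3), the maximum of $|f|$ is $|h|$ on the plane $c=1$, and it is $2|h|$ on each of the planes $c=\pm2$. ∎

### Proof of part (2)

Define
$$\varphi_m=\mu_{A_m}\circ\Phi_{4,5,u_m}\colon\mathcal C^{top}\to\mathbb Z .$$
The form $\Phi_{4,5,u_m}(T)$ has zero function, so $\varphi_m(K_l)=\delta_{lm}$. Also $\varphi_m(L_l)=0$, since $L_l$ is torsion.

By (2) with $c=0$, the form $\Phi_{2,5,u_m}(R_l)$ has group $\mathbb F$ and function $\delta_{lm}h\kappa$. Thus $B_m=\Phi_{2,5,u_m}(R_m)$ is an atom. Multiplication by $2$ is an isomorphism $B_m\cong-B_m$. Define
$$\psi_m=\mu_{B_m}\circ\Phi_{2,5,u_m}\colon\mathcal C^{top}\to\mathbb Z/2 .$$
Then $\psi_m(L_l)=\delta_{lm}$. Since $R_l$ is torsion, $\sigma_{R_l}=0$, and Lemma 4.3 gives $s^2_{C_l}=s^2_T$. So $\psi_m(K_l)=0$.

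By Proposition 4.4, only finitely many of the $\varphi_m$ and $\psi_m$ are nonzero on any given knot. Together they form the required homomorphism. ∎

## 6. Proof of Theorem B

Theorem 2.2 allows $f$ to take values in any torsion-free group. We may therefore use the multiplicities from one stage as the values of $f$ at the next.

### 6.1 Tame manifolds

Let $Y$ be a compact oriented manifold, possibly disconnected, with a class $\epsilon\in H^1(Y;\mathbb Z)$. Let $Y_\infty$ be the associated $\mathbb Z$-cover, with deck transformation $t$. Put $Y_d=Y_\infty/t^d$, and let $\epsilon_d$ classify the cover $Y_\infty\to Y_d$.

Call $Y$ *tame* if $H_*(Y_\infty;\mathbb F)$ is finite-dimensional. We use four standard facts.

**(T1)** Zero surgeries on knots and exteriors of slice discs are tame [Mln].

**(T2)** A $\mathbb Z/5$-cover of a tame manifold is tame. Indeed, $\mathbb F[\mathbb Z/5]$ has a filtration whose quotients are trivial modules.

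**(T3)** If $Y$ is tame, its homology twisted by $z^\epsilon$ vanishes for all but finitely many $z\in S^1$. Indeed, its chain complex over $\mathbb Z[t^{\pm1}]$ is acyclic over $\mathbb F(t)$. Ranks of matrices can only drop modulo $5$, so it is also acyclic over $\mathbb Q(t)$.

**(T4)** (Milnor duality [Mln].) If $Y$ is tame, then $Y_\infty$ satisfies Poincaré–Lefschetz duality over $\mathbb F$ in dimension $\dim Y-1$. So for a closed tame 3-manifold, the cup product is a nonsingular alternating form on $H^1(Y_\infty;\mathbb F)$. If $Y=\partial W$ with $W$ tame, the image of $H^1(W_\infty;\mathbb F)$ is its own annihilator.

A *periodic manifold* is a closed tame 3-manifold $Y$ together with a positive integer $r$, called its *scale*. We give $Y_d$ the scale $dr$. Disjoint unions are taken between manifolds of equal scale, and $2Y$ means $Y\sqcup Y$.

Let $\chi\in H^1(Y_\infty;\mathbb F)$. Some power $t^d$ fixes $\chi$, so by the Wang sequence $\chi$ is pulled back from a class $\chi'\in H^1(Y_d;\mathbb F)$. Let $Y^\chi$ be the $\mathbb Z/5$-cover of $Y_d$ classified by $\chi'$, with the pullback of $\epsilon_d$ and the scale $dr$. Define
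$$\delta(Y,\chi)=\frac1{dr}\int_{S^1}\Bigl(\rho(Y_d,\zeta^{\chi'}z^{\epsilon_d})-\rho(Y_d,z^{\epsilon_d})\Bigr)\,dz,$$
where $dz$ is normalized Haar measure.

A class on $Y_d$ that dies in $Y_\infty$ factors through $\epsilon_d$ on each component, so it already dies in some $Y_{dl}$. Hence any two choices of $(d,\chi')$ agree after passing to a further cyclic cover. Thus $Y^\chi$ is well defined up to the operation $Y\mapsto Y_l$.

The number $\delta(Y,\chi)$ is independent of the choices. To see this, compute the integrand from a 4-manifold bounding a multiple of $Y_d$. The twisted signature at $z$ of its $l$-fold cyclic cover is the sum of its own twisted signatures at the $l$-th roots of $z$. So replacing $d$ by $dl$ multiplies the integral by $l$.

### 6.2 The iterated invariants

We construct free abelian groups $V_k$ and invariants $\theta_k(Y)\in V_k$ of periodic manifolds such that:

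- **(a)** $\theta_k$ is additive under disjoint union;
- **(b)** $\theta_k(Y_d)=\theta_k(Y)$;
- **(c)** $\theta_k(Y)=0$ if $(Y,\epsilon)$ bounds a tame 4-manifold.

Put $V_0=0$. Given $\theta_k$, let $X_k(Y)$ be the skew-symmetric weighted form with group $H^1(Y_\infty;\mathbb F)$, the cup product form, the identity isometry, and the function
$$f(\chi)=\bigl(\delta(Y,\chi),\ \theta_k(Y^\chi)-5\theta_k(Y)\bigr)\in\mathbb R\oplus V_k .$$
This function is well defined by (b). We have $f(0)=0$ by (a), since $Y^0$ is five copies of $Y$.

Let $\theta_{k+1}(Y)$ consist of $\theta_k(Y)$ together with all the integer multiplicities of $X_k(Y)$. By Theorem 2.2, it takes values in a free abelian group $V_{k+1}$.

Properties (a) and (b) for $\theta_{k+1}$ hold because $X_k(Y\sqcup Y')=X_k(Y)\oplus X_k(Y')$ and $X_k(Y_d)=X_k(Y)$.

For (c), suppose $Y=\partial W$ with $W$ tame. Let $\chi$ lie in the image $L$ of $H^1(W_\infty;\mathbb F)$. We may choose $d$ and $\chi'$ so that $\chi'$ extends over $W_d$. By (T2), $Y^\chi$ bounds a tame $\mathbb Z/5$-cover of $W_d$. So $\theta_k(Y^\chi)=0=\theta_k(Y)$.

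The homology of this cover twisted by $z^{\epsilon_d}$ is the sum, over $a\in\mathbb F$, of the homology of $W_d$ twisted by $\zeta^{a\chi'}z^{\epsilon_d}$. By (T3) it vanishes for almost all $z$, so $\delta(Y,\chi)=0$. By (T4), $L$ is therefore a metabolizer of $X_k(Y)$. This proves (c).

For a knot $K$, put $\theta_k(K)=\theta_k(M(K))$, with scale $1$. The cobordism of Lemma 4.1 from $M(K)\sqcup M(K')$ to $M(K\#K')$ is tame by Mayer–Vietoris, and so is $M(K)\times[0,1]$. Together with (a), (c) and (T1), this shows that
$$\theta_k\colon\mathcal C^{top}\to V_k$$
is a homomorphism.

A nonsingular alternating form over $\mathbb F$ always has a Lagrangian subspace. So Corollary 2.3 gives the following.

**Lemma 6.1.** *If $\theta_{k+1}(Y)=0$, there is a subspace $L=L^\perp$ of $H^1((2Y)_\infty;\mathbb F)$ such that $\delta(2Y,\chi)=0$ and $\theta_k((2Y)^\chi)=0$ for all $\chi\in L$.*

### 6.3 A game on surface groups

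We have no control over the subspaces $L$ in Lemma 6.1. The next lemma shows that their dimensions are enough.

Let $\pi$ be the fundamental group of a closed surface of genus two, with derived series $\pi^{(n)}$. For a finite index subgroup $P$, let $g(P)$ be the genus of the corresponding cover.

Consider the following game, starting at $P=\pi$. In each move, an opponent names a subspace of $\operatorname{Hom}(P,\mathbb F)$ of dimension at least $g(P)$. We choose $\chi$ in that subspace and replace $P$ by $\ker\chi$.

**Lemma 6.2.** *For each $n$ there is a $k$ such that we can force $\pi^{(n)}\not\subset P$ in $k$ moves.*

*Proof.* Once this condition holds, it persists. There are finitely many options at each move. So by König's lemma it suffices to give a strategy that always succeeds eventually.

We use induction on $n$. For $n=0$, choose any $\chi\neq0$. Now put $D=\pi^{(n)}$, and suppose we have reached a subgroup $P_0$ not containing $D$.

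Let $\Gamma=P_0D$ and $g=g(\Gamma)\ge2$. The index $[\Gamma:P_0]$ is a nontrivial power of $5$, so
$$g(P_0)\ge5(g-1)+1>2g .$$
The homomorphisms $P_0\to\mathbb F$ that vanish on $P_0\cap D$ form the space $\operatorname{Hom}(\Gamma/D,\mathbb F)$, which has dimension at most $2g$. We can therefore choose $\chi$ to be nonzero on $P_0\cap D$. Its kernel $P_1$ satisfies $P_1D=\Gamma$. Continuing in this way gives $P_0\supset P_1\supset\cdots$ with $P_jD=\Gamma$ and $g(P_j)>5^j$.

If some $P_j$ does not contain $D'=[D,D]$, we are done. Until that happens, put
$$G_j=P_j/D',\qquad h_j=\dim H_1(G_j;\mathbb F),\qquad B=D/D'.$$
We claim that $h_{j+1}\le h_j+2g$.

The quotient $G_j/G_{j+1}\cong\mathbb Z/5$ is generated by an element $a\in B\cap G_j$. Since $B$ is abelian, conjugation by $a$ fixes the image of $B\cap G_{j+1}$ in $H_1(G_{j+1};\mathbb F)$. That image has codimension $\dim H_1(\Gamma/D;\mathbb F)\le2g$. Hence $a-1$ has rank at most $2g$ on $H_1(G_{j+1};\mathbb F)$. The five-term exact sequence
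$$H_2(\mathbb Z/5;\mathbb F)\to\operatorname{coker}(a-1)\to H_1(G_j;\mathbb F)\to H_1(\mathbb Z/5;\mathbb F)\to0$$
shows that the cokernel has dimension at most $h_j$. This proves the claim.

So $h_j$ grows at most linearly, and eventually $h_j<g(P_j)$. At that point the opponent's subspace contains some $\chi$ that is nonzero on $D'=\pi^{(n+1)}$. We choose it. ∎

### 6.4 The test knots

Let $Q$ be the square knot. It is ribbon and fibred of genus two, so $\pi_1(M(Q)_\infty)=\pi$.

Let $\mathcal E\subset\pi^{(n)}$ be a finite set. Lift its elements to the $n$-th derived subgroup of the knot group, and represent them by curves in $S^3\setminus Q$. By crossing changes among these curves, arrange that they form an unlink.

Let $J$ be the sum of $2m$ copies of the trefoil of positive signature. Then $J$ has Arf invariant zero, and $\sigma_J(\zeta^a)=4m$ for all $a\ne0$. Let $Q(\mathcal E,m)$ be obtained by infecting $Q$ by $J$ along every curve. Infection of a slice knot by knots of Arf invariant zero, along curves in the $n$-th derived subgroup, gives an $n$-solvable knot ([COT04, Proposition 3.1], [CT]). So
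$$Q(\mathcal E,m)\in\mathcal F_n .$$

Let $Y$ be obtained from $M(Q)$ by a sequence of the operations $Y\mapsto2Y$ and $Y\mapsto Y^\chi$. It is a finite cover of $M(Q)$. Say that $\mathcal E$ *lifts to* $Y$ if each component of the preimage of each infection curve maps homeomorphically onto that curve. In that case, let $Y[J]$ be obtained by infecting along all these components.

Collapsing each copy of the exterior of $J$ to a solid torus gives a degree one map $Y[J]\to Y$. It induces a homology isomorphism of infinite cyclic covers, which we use to identify the cup product forms. Lemma 4.1 gives
$$\delta(Y[J],\chi)=\delta(Y,\chi)+4m\,c(Y,\chi).\tag{4}$$
Here $c(Y,\chi)\geq0$ is $1/(dr)$ times the number of lifted infection curves in $Y_d$ on which $\chi'$ is nonzero. It does not depend on $m$. If $c(Y,\chi)=0$, then $\mathcal E$ lifts to $Y^\chi$, and
$$(Y[J])^\chi=Y^\chi[J].\tag{5}$$

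**Lemma 6.3.** *If $\mathcal E\subset\pi^{(n)}$, then $\theta_n(Q(\mathcal E,m))=0$.*

*Proof.* We prove the following by induction on $k$. Suppose that $\mathcal E$ lifts to $Y$, and that every lifted curve lies in the $k$-th derived subgroup of the fundamental group of its component of $Y_\infty$. Then $\theta_k(Y[J])=\theta_k(Y)$.

The case $k=0$ is trivial. Under the hypothesis for $k+1$, every $\chi$ vanishes on the lifted curves, and $Y^\chi$ satisfies the hypothesis for $k$. By (4), (5) and induction, $X_k(Y[J])\cong X_k(Y)$. This proves the inductive step.

Now take $Y=M(Q)$ and use that $Q$ is slice. ∎

**Lemma 6.4.** *For each $n$ there are $k$, $m$ and a finite set $\mathcal E\subset\pi^{(n)}$ with $\theta_k(Q(\mathcal E,m))\neq0$.*

*Proof.* Take $k$ from Lemma 6.2. There are finitely many subgroups $P\subset\pi$ of index at most $5^k$. For each one that does not contain $\pi^{(n)}$, put an element of $\pi^{(n)}\setminus P$ into $\mathcal E$.

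Consider towers
$$Y(0)=M(Q),\qquad Y(j+1)=(2Y(j))^{\chi_j}\qquad(0\le j<k),$$
with one fixed choice of $(d,\chi')$ for each character. There are finitely many such towers. By (4), we can choose $m$ so large that the following holds in all of them: if $\mathcal E$ lifts to $Y(j)$ and $\delta(2Y(j)[J],\chi)=0$, then $c(2Y(j),\chi)=0$.

Suppose that $\theta_k(Q(\mathcal E,m))=0$. We construct a tower such that $\mathcal E$ lifts to $Y(j)$ and $\theta_{k-j}(Y(j)[J])=0$ for each $j$. Along the way we follow one based component of $Y(j)_\infty$, with fundamental group $P_j\subset\pi$.

Given $Y(j)$, apply Lemma 6.1 to $Y(j)[J]$ to obtain $L$. The space $\operatorname{Hom}(P_j,\mathbb F)$ is an orthogonal summand of $H^1((2Y(j))_\infty;\mathbb F)$. Let $A$ be the projection of $L$ to this summand. Its annihilator there is $L\cap\operatorname{Hom}(P_j,\mathbb F)$, which is contained in $A$. Hence $\dim A\ge g(P_j)$.

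Treat $A$ as the opponent's move, and choose $\chi_j\in L$ projecting to our reply from Lemma 6.2. Since $\delta(2Y(j)[J],\chi_j)=0$, we have $c(2Y(j),\chi_j)=0$. So $\mathcal E$ lifts to $Y(j+1)$. By (5) and Lemma 6.1, $\theta_{k-j-1}(Y(j+1)[J])=0$. We follow a component with group $P_{j+1}=\ker(\chi_j|_{P_j})$.

At the end, $P_k$ has index at most $5^k$ and does not contain $\pi^{(n)}$. But $\mathcal E$ lifts to $Y(k)$, so $\mathcal E\subset P_k$. This contradicts the choice of $\mathcal E$. ∎

### 6.5 Conclusion

Apply Lemmas 6.3 and 6.4 repeatedly. We obtain integers $n_1<k_1<n_2<k_2<\cdots$ and knots $Q_i\in\mathcal F_{n_i}$ with
$$\theta_{n_i}(Q_i)=0,\qquad \theta_{k_i}(Q_i)\ne0 .$$
Let $\lambda_i\colon\mathcal C^{top}\to\mathbb Z$ be a coordinate of $\theta_{k_i}$ that is nonzero on $Q_i$. For $j>i$, the invariant $\theta_{n_j}$ includes $\theta_{k_i}$, so $\lambda_i(Q_j)=0$.

Put $\lambda=(\lambda_i)_i\colon\mathcal C^{top}\to\prod_i\mathbb Z$. The elements $\lambda(Q_i)$ are linearly independent, and $\mathcal F_n$ contains all but finitely many of the $Q_i$. So $\lambda(\mathcal F_n)$ has infinite rank. It is a countable subgroup of $\prod_i\mathbb Z$, hence free by Specker's theorem [Spe]. Therefore the surjection $\mathcal F_n\to\lambda(\mathcal F_n)\cong\mathbb Z^\infty$ splits. ∎
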